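\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\I}{\mathcal I}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Constant $Q$-curvature on conic manifolds]{Existence and uniqueness of constant $Q$-curvature metrics on conic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify constant $Q$-curvature metrics on $S^n$, $n\ge3$, with any number of conic points of index in $(-1,0)$. Apart from the football, such a metric exists exactly in the subcritical case, and it is unique. The proof rests on a sharp Lichnerowicz type inequality for the critical GJMS operator. On general conic manifolds, we settle the subcritical existence problem with no hypothesis on the Paneitz operator. We also show that both nonexistence and uniqueness can fail on 4-manifolds of positive Yamabe constant.
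\end{abstract}

\maketitle

\section{Introduction}

This paper concerns conic metrics of constant $Q$-curvature. We begin with the equation and what is known about it. We then state our results and outline the proofs.

Let $(M^n,g_0)$ be a closed connected manifold of even dimension $n\ge4$, or the round sphere of any dimension $n\ge3$. Write $P$ for its critical GJMS operator and $Q_0$ for its $Q$-curvature. If $g=e^{2u}g_0$, then $P_g=e^{-nu}P$ and $Pu+Q_0=Q_ge^{nu}$. In dimension four,
\[
P=\Delta^2-\dv\big((\tfrac23Rg_0-2\Ric)\nabla\big),\qquad Q_0=-\tfrac16\Delta R-\tfrac12|\Ric|^2+\tfrac16R^2.
\]
On $S^n$, we have $Q_0=(n-1)!$, and $P$ acts on spherical harmonics of degree $j$ by $j(j+1)\cdots(j+n-1)$. Put $\gamma_n=(n-1)!|S^n|/2$.

For smooth 4-manifolds, Chang and Yang \cite{CY} found a conformal metric of constant $Q$-curvature when $P\ge0$, $\Ker P=\R$ and $\int Q_0<16\pi^2$. Gursky \cite{Gu} proved that the first two conditions hold if the Yamabe constant and $\int Q_0$ are positive. Djadli and Malchiodi \cite{DM} and Ndiaye \cite{N} obtained existence under generic assumptions.

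Now consider a divisor $D=\sum_{i=1}^k\beta_ip_i$ with distinct points $p_i$ and $-1<\beta_1\le\dots\le\beta_k<0$. If $D=0$, put $\beta_1=0$. A \emph{constant $Q$-curvature metric with divisor $D$} is a metric $e^{2u}g_0$ such that $u,e^{nu}\in L^1$ and
\begin{equation}\label{eq}
Pu+Q_0=c\,e^{nu}-\gamma_n\sum_i\beta_i\delta_{p_i}
\end{equation}
in the sense of distributions, for some constant $c$. For $n=4$, these are the weak solutions studied by Fang and Ma \cite{FM}; see Lemma \ref{corr}. Set
\[
\kappa=\gamma_n^{-1}Q_0\,dV_0+\sum_i\beta_i\delta_{p_i},\qquad \lambda=\kappa(M),
\]
so that $\gamma_n\lambda$ is the total $Q$-curvature of the conic metric.

\begin{defn}[\cite{T,FM}]
$(M,g_0,D)$ is \textbf{subcritical}, \textbf{critical} or \textbf{supercritical} according as $\lambda$ is less than, equal to or greater than $2(1+\beta_1)$.
\end{defn}

On $S^2$ the picture is complete. Troyanov \cite{T} solved the subcritical problem. Luo and Tian \cite{LT} showed that, for $k\ge3$, subcriticality is necessary and the solution is unique.

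The main theorem of \cite{FM} gives a solution on subcritical conic 4-manifolds with $P\ge0$ and $\Ker P=\R$. Hyder, Lin and Wei \cite{HLW} proved subcritical existence on $S^n$. Spheres with two conic points are treated in \cite{FM,HMM,AWZ} and in the recent work of Li, Li, Wei and Yang \cite{LLWY}. Jevnikar, Sire and Yang \cite{JSY} proved compactness when $\Ker P=\R$, and supercritical existence for positive indices on a class of manifolds other than spheres. Fang and Ma expected nonexistence results in the critical and supercritical cases with more points. To our knowledge, both this and uniqueness have remained open on $S^n$ for $n\ge3$ and $k\ge3$.

We first remove both hypotheses on $P$ from the theorem of Fang and Ma.

\begin{thm}\label{A}
Let $(M,g_0,D)$ be subcritical. Then \eqref{eq} has a solution if and only if every nonconstant $\phi\in\Ker P$ satisfies
\begin{equation}\label{ker}
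\frac1\lambda\int\phi\,d\kappa<\max_M\phi\quad\text{if }\lambda\ne0,\qquad \int\phi\,d\kappa=0\quad\text{if }\lambda=0.
\end{equation}
In particular, a solution exists whenever $\Ker P=\R$, even if $P$ has negative eigenvalues.
\end{thm}

For earlier work on the role of $\Ker P$ in the smooth problem, see \cite{Go,FR}.

Our main result is the Luo--Tian theorem for $Q$-curvature. On $S^n$ we have $\lambda=2+\sum\beta_i$, so $D$ is subcritical exactly when $|\beta_1|<\sum_{i\ge2}|\beta_i|$.

\begin{thm}\label{B}
Let $n\ge3$ and $k\ge1$. The sphere $S^n$ carries a constant $Q$-curvature metric with divisor $D$ if and only if one of the following holds.
\begin{enumerate}
\item[(i)] $|\beta_1|<|\beta_2|+\dots+|\beta_k|$. In this case the metric is unique up to scaling.
\item[(ii)] $k=2$ and $\beta_1=\beta_2$. In this case the metric is unique up to scaling and the conformal dilations fixing $p_1,p_2$.
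\end{enumerate}
\end{thm}

The restriction to negative indices matters, since symmetry breaks for positive ones \cite{LLWY}. The key to Theorem \ref{B} is the following estimate and its extension to singular metrics.

\begin{thm}\label{C}
Let $g$ be a smooth metric conformal to the round metric of $S^n$, $n\ge3$. If $Q_g\ge(n-1)!$, then the first positive eigenvalue of $P_g$ is at least $n!$, its value on the unit sphere.
\end{thm}

It is natural to hope that the nonexistence and uniqueness in Theorem \ref{B} extend to all 4-manifolds of positive Yamabe constant. Neither does.

\begin{thm}\label{D}
\begin{enumerate}
\item[(a)] There are smooth metrics on $\CP^2$, arbitrarily close to the Fubini--Study metric, with a point $p$ and a number $\beta_*\in(-1,0)$ such that the following holds. The divisor $\beta p$ is critical for $\beta=\beta_*$ and supercritical for $\beta<\beta_*$, and \eqref{eq} is solvable for all $\beta$ near $\beta_*$.
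\item[(b)] There is a conformal class on $\CP^2\#\overline{\CP}{}^2$, with positive Yamabe constant and $0<\int Q<16\pi^2$, which contains two non-isometric smooth metrics of unit volume and constant $Q$-curvature.
\end{enumerate}
\end{thm}

Part (b) contrasts with V\'etois's uniqueness theorem for positive Einstein classes \cite{V}. For nonuniqueness for the fourth order $Q$-curvature in dimensions at least five, see \cite{BPS}.

Our method is to work with the free energy of the volume measure, a device from statistical mechanics \cite{CLMP,K}. Its coercivity does not depend on the sign of $P$. On the sphere, we use the continuity method of Bando and Mabuchi \cite{BM} to show that every solution minimizes it. Their argument needs a spectral gap, which in K\"ahler geometry comes from a Ricci lower bound. The main new ingredient here is Lemma \ref{key}, an identity which turns a lower bound on $Q$ into such a gap. The examples in Theorem \ref{D} are $U(2)$-invariant and come from an ODE.

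Section 2 collects facts about potentials, and Section 3 proves Theorem \ref{A}. Theorems \ref{C}, \ref{B} and \ref{D} are proved in Sections 4, 5 and 6, respectively.

\section{Potentials and entropy}

Let $G$ be $\gamma_n$ times the kernel of the generalized inverse of $P$. It is symmetric and smooth off the diagonal. Since $P$ has principal symbol $|\xi|^n$, the standard parametrix construction gives $G(x,y)=-\log d(x,y)+O(1)$; compare \cite[Lemma 2.1]{N}. We add a constant so that $G\ge0$. On $S^n\subset\R^{n+1}$ we take $G=\log(2/|x-y|)$. For measures $\mu,\mu'$, put
\[
U^\mu=\int G(\cdot,y)\,d\mu(y),\qquad \I(\mu,\mu')=\int U^\mu d\mu',\qquad \I(\mu)=\I(\mu,\mu).
\]
If $\mu$ annihilates $\Ker P$, then $PU^\mu=\gamma_n\mu$. On $S^n$, $\I$ is positive definite on $L^p$ densities of total mass zero, $p>1$.

The map $y\mapsto G(\cdot,y)$ is continuous into $L^q$ for every $q<\infty$. Hence weak convergence of probability measures implies $L^q$ convergence of their potentials. Also, for $p>1$, the potentials of a bounded set of $L^p$ densities form a precompact subset of $C(M)$.

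Let $\pi$ be the probability measure proportional to $e^{-nU^\kappa}dV_0$. Its density is comparable to $\prod d(\cdot,p_i)^{n\beta_i}$, so it lies in $L^p$ for some $p>1$. For a probability measure $m$, define
\[
\Ent(m)=\int\log\frac{dm}{d\pi}\,dm\in[0,\infty],\qquad F(m)=\Ent(m)-\frac{n\lambda}2\I(m),
\]
the latter when $\Ent(m)<\infty$. The entropy is convex and weakly lower semicontinuous, and Jensen's inequality gives
\begin{equation}\label{gibbs}
\int f\,dm\le\Ent(m)+\log\int e^f d\pi.
\end{equation}
The next lemma is the argument of Brezis and Merle \cite{BrM}.

\begin{lem}\label{exp}
\begin{enumerate}
\item[(a)] If $0<\tau<1+\beta_1$, then all probability measures $m$ satisfy $\int e^{n\tau U^m}d\pi\le C_\tau$ and $n\tau\I(m)\le\Ent(m)+\log C_\tau$.
\item[(b)] Suppose that $m(B_r(x))\to0$ as $r\to0$, uniformly in $x$ and in a family of probability measures $m$. Then $\int e^{qU^m}d\pi$ is bounded on the family for each $q$. This applies to a single measure without atoms, and to any family on which $\I$ is bounded.
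\end{enumerate}
\end{lem}

\begin{proof}
(a) By Jensen's inequality, $e^{n\tau U^m}\le C\int d(\cdot,y)^{-n\tau}dm(y)$. Moreover,
\[
d(x,p_i)^{n\beta_i}d(x,y)^{-n\tau}\le d(x,p_i)^{n(\beta_i-\tau)}+d(x,y)^{n(\beta_i-\tau)},
\]
and $\beta_i-\tau>-1$. This proves the first bound. The second follows from \eqref{gibbs}.

(b) Choose $r$ so that $q\,m(B_{2r}(x))\le n\tau$ always holds. On $B_r(x)$ we have $qU^m\le C+n\tau U^{m_x}$, where $m_x$ is the normalized restriction of $m$ to $B_{2r}(x)$. Apply (a) and cover $M$ by finitely many balls. For the last assertion, note that $m(B_r)^2(\log\frac1{2r}-C)\le\I(m)$.
\end{proof}

\begin{lem}\label{corr}
Passing to the normalized volume measure identifies solutions of \eqref{eq}, up to scaling, with probability measures $m$ such that
\begin{equation}\label{mf}
m=e^{n\lambda U^m+\phi}\pi\ \text{ for some }\phi\in\Ker P,\qquad \lambda m-\kappa\perp\Ker P.
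\end{equation}
For every solution, $U^m$ is continuous, $u$ is smooth away from the $p_i$, and $u-\beta_i\log d(\cdot,p_i)$ is bounded near $p_i$.
\end{lem}

\begin{proof}
Equation \eqref{eq} reads $Pu=\gamma_n(\lambda m-\kappa)$. This holds exactly when $\lambda m-\kappa\perp\Ker P$ and $u-\lambda U^m+U^\kappa\in\Ker P$, which gives \eqref{mf}. By Lemma \ref{exp}(b), $m$ has an $L^p$ density for some $p>1$. So $U^m$ is continuous, and elliptic regularity gives the rest.
\end{proof}

For $n=4$, subtract from $u$ the cut-off terms $\beta_i\log d(\cdot,p_i)$. The remainder $w$ has $Pw\in L^p$ for some $p>1$, so $w\in H^2$. Conversely, $w\in H^2$ implies $e^{4u}\in L^1$ by Adams' inequality. Thus our solutions are those of \cite{FM}.

\section{Proof of Theorem \ref{A}}

A solution $m$ of \eqref{mf} has a positive density, so \eqref{ker} is necessary. Assume \eqref{ker}. If $\lambda=0$, then $u=-U^\kappa$ is a solution. Let $\lambda\ne0$, put $c(\phi)=\lambda^{-1}\int\phi\,d\kappa$, and let $\mathcal C$ be the set of probability measures of finite entropy with $\int\phi\,dm=c(\phi)$ for all $\phi\in\Ker P$.

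\emph{Step 1.} Suppose $e^{q|f|}\in L^1(\pi)$ for all $q$. The convex function $\phi\mapsto\log\int e^{f+\phi}d\pi-c(\phi)$ is defined on the finite dimensional space $\Ker P/\R$. By \eqref{ker}, it tends to $+\infty$ along every ray, so it has a minimum point $\phi_f$. Normalize $\phi_f$ so that $m_f=e^{f+\phi_f}\pi$ has mass one. Then $m_f\in\mathcal C$, and for $m\in\mathcal C$,
\[
\Ent(m)-\int f\,dm-c(\phi_f)=\int\log\frac{dm}{dm_f}\,dm\ge0.
\]
So $\mathcal C$ is nonempty, and $m_f$ is the only minimizer of $\Ent(m)-\int f\,dm$ on $\mathcal C$.

\emph{Step 2.} Choose $\tau>0$ with $\lambda/2<\tau<1+\beta_1$. By Lemma \ref{exp}(a), $F\ge\varepsilon\Ent-C$ for some $\varepsilon>0$. Thus $\Ent$ and $\I$ are bounded along a minimizing sequence $m_j$ for $F$ on $\mathcal C$, and a subsequence converges weakly to some $m\in\mathcal C$. Put $h_j=U^{m_j}-U^m$. Then $h_j\to0$ in $L^1(\pi)$, and Lemma \ref{exp}(b) gives $\int e^{q|h_j|}d\pi\to1$ for every $q$. By \eqref{gibbs},
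\[
|\I(m_j)-\I(m)|\le\int|h_j|\,d(m_j+m)\le\frac Cq+o(1),
\]
with $C$ independent of $q$. Hence $\I(m_j)\to\I(m)$, and $m$ minimizes $F$.

\emph{Step 3.} Let $m'\in\mathcal C$ and $f=n\lambda U^m$. By convexity of the entropy,
\[
0\le F\big((1-s)m+sm'\big)-F(m)\le s\Big[\Ent(m')-\Ent(m)-\int f\,d(m'-m)\Big]+O(s^2).
\]
Step 1 now gives $m=m_f$, which is \eqref{mf}. \qed

\begin{rem}\label{inv}
If a compact group of isometries preserves $D$, we may minimize over invariant measures. This gives an invariant solution.
\end{rem}

\section{A Lichnerowicz type inequality}

In this section and the next, $M=S^n$ with $n\ge3$. Let $\mu\ge0$ be a smooth measure of mass $2$. Put $u=U^\mu$ and $g=e^{2u}g_0$, so that $Q_gdV_g=\gamma_n\mu$. Define
\[
\ell(x,y)=\log|x-y|+\tfrac12\big(u(x)+u(y)\big).
\]
For a smooth function $\psi$, let
\[
\Gamma_\psi(x,y)=|d\psi(x)\wedge d_x\ell(x,y)|_g^2,
\]
where $|a\wedge b|^2=|a|^2|b|^2-\langle a,b\rangle^2$. We bound the Ricci term in Bochner's formula and the logarithmic energy by integrals of this one quantity.

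The first lemma is a version on the sphere of the observation of Li and Xu \cite{LX} that $Q\ge0$ forces nonnegative curvature for complete normal metrics.

\begin{lem}\label{ric}
$\displaystyle\Ric_g(\nabla\psi,\nabla\psi)(x)=2(n-2)\int\Gamma_\psi(x,y)\,d\mu(y)$.
\end{lem}

\begin{proof}
For fixed $y$, the metric $e^{-4\ell(\cdot,y)}g$ is flat. The transformation law of the Ricci tensor gives
\[
\Ric_g=-2(n-2)\nabla^2\ell-2(\Delta\ell)g+4(n-2)\big(|d\ell|^2g-d\ell\otimes d\ell\big).
\]
Integrate in $y$ against $\mu/2$. All terms are $O(|x-y|^{-2})$, hence integrable. The second derivatives drop out because $\int\ell(x,y)\,d\mu(y)$ is constant.
\end{proof}

\begin{lem}\label{key}
If $f=\Delta_g\psi$, then
\[
\I(f\,dV_g)\le\frac{2(n-2)}{n-1}\iint\Gamma_\psi(x,y)\,dV_g(x)\,dV_g(y).
\]
\end{lem}

\begin{proof}
Use stereographic coordinates, in which $g=e^{2v}|dx|^2$ and
\[
\ell=\log|x-y|+\tfrac12\big(v(x)+v(y)\big).
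\]
From now on, norms and derivatives are Euclidean. Put $z=x-y$, $w=z/|z|^2$, and let $\mathcal R=I-2zz^T/|z|^2$ be the reflection in $z^\perp$. Then $D_xw=\mathcal R/|z|^2$ and $\dv_xw=(n-2)/|z|^2$.

Let $Y=e^{(n-2)v}d\psi$. Then $f\,dV_g=\dv Y\,dx$, $Y=O(|x|^{2-2n})$ and $DY=O(|x|^{1-2n})$. This decay justifies the integrations by parts below. Since $f$ has mean zero,
\begin{equation}\label{energy}
\I(f\,dV_g)=-\iint\log|z|\,\dv Y(x)\dv Y(y)=\iint\frac{\langle \mathcal RY(x),Y(y)\rangle}{|z|^2}.
\end{equation}

Put $a=\frac1{2(n-2)}$. Because $dY=(n-2)\,dv\wedge Y$, the 2-form $A(x,y)=Y(x)\wedge d_x\ell(x,y)$ satisfies
\[
A(x,y)=Y(x)\wedge w-a\,dY(x),\qquad A(y,x)=-Y(y)\wedge w-a\,dY(y).
\]
Also $|A(x,y)|=e^{nv(x)}\Gamma_\psi(x,y)^{1/2}$. Let $\mathcal R$ act on 2-forms in the natural way. We claim that
\begin{equation}\label{id}
\iint\langle\mathcal RA(x,y),A(y,x)\rangle\,dx\,dy=\frac{n-1}{2(n-2)}\,\I(f\,dV_g).
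\end{equation}
The lemma follows, since the integrand is at most
\[
\tfrac12e^{nv(x)+nv(y)}\big(\Gamma_\psi(x,y)+\Gamma_\psi(y,x)\big).
\]

To prove \eqref{id}, note that $\mathcal R(b\wedge w)=-b\wedge w$ for every vector $b$. So the integrand equals
\begin{multline*}
\langle Y(x)\wedge w,Y(y)\wedge w\rangle-a\langle dY(x),Y(y)\wedge w\rangle\\
+a\langle Y(x)\wedge w,dY(y)\rangle+a^2\langle dY(x),\mathcal R\,dY(y)\rangle.
\end{multline*}
For a constant 2-form $\omega$,
\[
(\mathcal R\omega)_{ij}=\omega_{ij}-2|z|^{-2}(z_iz_l\omega_{lj}+\omega_{il}z_lz_j),\qquad \partial_{x_i}(\mathcal R\omega)_{ij}=-2(n-2)w_l\omega_{lj}.
\]
Hence
\[
\int\langle dY(x),\mathcal R\omega\rangle\,dx=-2(n-2)\int\langle Y(x)\wedge w,\omega\rangle\,dx,
\]
and the last two terms cancel after integration in $x$. For the second term, we use
\[
\int\langle dY(x),b\wedge w\rangle\,dx=\int\frac{\langle((n-2)I-\mathcal R)Y(x),b\rangle}{|z|^2}\,dx.
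\]
The first term is $\langle(I+\mathcal R)Y(x),Y(y)\rangle/(2|z|^2)$. Since
\[
\frac{I+\mathcal R}2-\frac{(n-2)I-\mathcal R}{2(n-2)}=\frac{n-1}{2(n-2)}\,\mathcal R,
\]
\eqref{id} follows from \eqref{energy}.
\end{proof}

Bochner's formula and the inequality $|\nabla^2\psi|^2\ge(\Delta\psi)^2/n$ give
\[
\int f^2dV_g\ge\frac n{n-1}\int\Ric_g(\nabla\psi,\nabla\psi)\,dV_g.
\]
Combining this with the two lemmas, we obtain, for any positive multiple $\rho$ of $dV_g$,
\begin{equation}\label{deficit}
\int f^2d\rho-n\I(f\rho)\ge\frac{2n(n-2)}{n-1}\iint\Gamma_\psi(x,y)\,d\rho(x)\,d(\mu-\rho)(y).
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}]
Take $\mu=Q_gdV_g/\gamma_n$ and $\rho=(n-1)!\,dV_g/\gamma_n\le\mu$. Then $g$ is a constant multiple of $e^{2U^\mu}g_0$. If $P_gf=\Lambda f$ with $\Lambda>0$, then $f$ has mean zero and $(n-1)!f-\Lambda U^{f\rho}$ is constant. By \eqref{deficit},
\[
(n-1)!\int f^2d\rho=\Lambda\I(f\rho)\le\frac\Lambda n\int f^2d\rho.\qedhere
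\]
\end{proof}

We now allow singularities.

\begin{prop}\label{gap}
Let $\mu\ge0$ be any measure of mass $2$. Suppose that $\rho=c\,e^{nU^\mu}dV_0$, $c>0$, has density in $L^p$ for some $p>1$, and that $\rho\le\mu$. Then
\[
n\I(f\rho)\le\int f^2d\rho
\]
for all continuous $f\not\equiv0$ with $\int f\,d\rho=0$. The inequality is strict if $\mu$ has at least three atoms and $U^\mu$ is continuous outside a finite set.
\end{prop}

\begin{proof}
Let $\eta_j\ge0$ be smooth rotation invariant mollifiers. Put $\mu_j=\mu*\eta_j$ and $\rho_j=c\,e^{nU^{\mu_j}}dV_0$. Since $U^{\mu_j}=U^\mu*\eta_j$, Jensen's inequality gives $\rho_j\le\rho*\eta_j$. Therefore
\[
\mu_j-\rho_j\ge(\mu-\rho)*\eta_j\ge0,
\]
and $\rho_j\to\rho$ in $L^p$ by dominated convergence. Choose smooth $f_j\to f$ uniformly with $\int f_j\,d\rho_j=0$. Solve $\Delta_{g_j}\psi_j=f_j$, where $g_j=e^{2U^{\mu_j}}g_0$. Passing to the limit in \eqref{deficit} proves the inequality.

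Suppose that equality holds and that $y_1,y_2,y_3$ are atoms of $\mu$. Then the right side of \eqref{deficit} tends to zero as $j\to\infty$. Let $B$ be a small closed ball disjoint from the circle through $y_1,y_2,y_3$ and from the finite exceptional set.

For fixed $x$, the map $y\mapsto\theta_y=d_x\log|x-y|$ is a multiple of the stereographic projection from $x$. So $\theta_{y_1},\theta_{y_2},\theta_{y_3}$ are not collinear when $x\in B$. This remains true, uniformly, when each $y_i$ moves in a small neighborhood $W_i$. Since $d_x\ell_j(x,y)-\theta_y$ does not depend on $y$, taking differences gives
\[
|\zeta|^2\le C\sum_{i=1}^3|\zeta\wedge d_x\ell_j(x,y_i')|^2\qquad(x\in B,\ \zeta\in T_x^*S^n,\ y_i'\in W_i),
\]
with $C$ independent of $j$. The masses $(\mu_j-\rho_j)(W_i)$ are bounded below, and the metrics $g_j$ are uniformly equivalent on $B$. Hence $\int_B|d\psi_j|^2\to0$. For smooth $\chi$ supported in $B$,
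\[
\int\chi f\,d\rho=-\lim\int\langle d\chi,d\psi_j\rangle_{g_j}d\rho_j=0.
\]
Such balls cover a dense set, so $f\equiv0$, a contradiction.
\end{proof}

\section{Uniqueness and nonexistence on spheres}

Put $\nu=\sum|\beta_i|\delta_{p_i}$. Then $\lambda+\nu(S^n)=2$, and $\pi$ is proportional to $e^{nU^\nu}dV_0$. Let $\mathcal P$ be the set of probability measures $m$ for which $\log(dm/d\pi)$ is bounded. By Lemma \ref{corr}, solutions are the measures $m\in\mathcal P$ proportional to $e^{n\lambda U^m}\pi$.

Let $\lambda>0$. We call a solution $m$ \emph{stable} if
\[
n\lambda\I(fm)<\int f^2dm\quad\text{for all continuous }f\not\equiv0\text{ with }\int f\,dm=0.
\]
Apply Proposition \ref{gap} with $\mu=\lambda m+\nu$ and $\rho=\lambda m$. It shows that the non-strict inequality always holds, and that \emph{every solution is stable when $k\ge3$}.

The next proposition follows the scheme of \cite{BM}. In it, we also allow $\nu$ to contain a nonnegative multiple of an element of $\mathcal P$, keeping $\lambda=2-\nu(S^n)>0$. This changes $\pi$ by a factor bounded above and below, so $\mathcal P$ and Lemma \ref{exp} are unaffected.

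\begin{prop}\label{min}
If $m_0$ is a stable solution, then $F(m_0)<F(m')$ for all $m'\in\mathcal P\setminus\{m_0\}$.
\end{prop}

\begin{proof}
For $0\le s\le\lambda$, put $F_s(m)=F(m)+\frac{ns}2\I(m-m')$. For $v\in C(S^n)$, let $m(v)=e^v\pi/\int e^vd\pi$. Consider the equation
\begin{equation}\label{path}
v=n(\lambda-s)U^{m(v)}+nsU^{m'},
\end{equation}
whose solutions give critical points $m=m(v)$ of $F_s$. At $s=0$ it has the solution $v_0=n\lambda U^{m_0}$.

\emph{Openness.} The linearization of \eqref{path} in $v$ is the identity minus a compact operator. An element $\dot v$ of its kernel gives $f=\dot v-\int\dot v\,dm$ with
\[
H_s(f):=\int f^2dm-n(\lambda-s)\I(fm)=0.
\]
We claim that $H_s$ is positive definite, so that $f=0$ and then $\dot v=0$. For $s=0$ and $m=m_0$, this is our hypothesis. For $s>0$, the measure $\mu=(\lambda-s)m+sm'+\nu$ has mass $2$, and $m$ is proportional to $e^{nU^\mu}dV_0$. Since $m,m'\in\mathcal P$, we have $\mu\ge\tau m$ for some $\tau>\lambda-s$. Proposition \ref{gap} gives $n\tau\I(fm)\le\int f^2dm$, which proves the claim. By the implicit function theorem, $v_0$ lies on a smooth branch $v_s$. Write $m_s=m(v_s)$.

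\emph{Closedness.} Write $\dot m_s=fm_s$. Differentiating \eqref{path} gives
\[
\dot v_s-n(\lambda-s)U^{fm_s}=-nU^{m_s-m'}.
\]
Integrating against $fm_s$, we find
\[
\frac d{ds}\I(m_s-m')=-\frac2nH_s(f)\le0.
\]
As $U^{m'}$ is bounded, $\I(m_s)$ is bounded along the branch. Since $v_s\ge0$, Lemma \ref{exp}(b) bounds the densities of $m_s$ in $L^p$ for some $p>1$. Hence the $v_s$ are precompact in $C(S^n)$. Every limit solves \eqref{path} and has invertible linearization, so the branch extends to $s=\lambda$.

\emph{Conclusion.} Because $m_s$ is a critical point of $F_s$,
\[
\frac d{ds}F_s(m_s)=\frac n2\I(m_s-m')\ge0,
\]
with strict inequality at $s=0$. Up to a constant, $F_\lambda(m)=\Ent(m)-n\lambda\int U^{m'}dm$, and by \eqref{gibbs} this is minimized by $m_\lambda$. Therefore
\[
F(m_0)<F_\lambda(m_\lambda)\le F_\lambda(m')=F(m').\qedhere
\]
\end{proof}

\begin{lem}\label{all}
If $\lambda>0$, every solution $m_0$ minimizes $F$ on $\mathcal P$.
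\end{lem}

\begin{proof}
For $0<s<\lambda$, $m_0$ is a stable solution for the data $(\lambda-s,\nu+sm_0)$. The free energy of these data is $F(m)+\frac{ns}2\I(m-m_0)$ plus a constant. Apply Proposition \ref{min} and let $s\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
\emph{Subcritical case.} A solution exists by Theorem \ref{A}. If $\lambda>0$, then $k\ge3$, so every solution is the strict minimizer of $F$. If $\lambda\le0$, two solutions satisfy
\[
0\le\int\log\frac{dm_1}{dm_2}\,d(m_1-m_2)=n\lambda\I(m_1-m_2)\le0.
\]
In both cases the solution is unique.

In the remaining cases, $\lambda\ge2(1+\beta_1)>0$.

\emph{Supercritical case.} Let $m_r$ be the normalized restriction of $\pi$ to $B_r(p_1)$. Then
\[
F(m_r)\le n\Big(1+\beta_1-\frac\lambda2\Big)\log\frac1r+C\to-\infty\quad\text{as }r\to0.
\]
The measures $(1-\varepsilon)m_r+\varepsilon\pi$ show that $F$ is unbounded below on $\mathcal P$. By Lemma \ref{all}, there is no solution.

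\emph{Critical case with $k\ge3$.} A solution would be stable, so the linearization of \eqref{path} at $s=0$ would be invertible. The density of $\pi$ depends continuously on $\beta_1$ in $L^p$. By the implicit function theorem, the solution would persist when $\beta_1$ is slightly decreased. The new divisor is supercritical, a contradiction.

\emph{Critical case with $k\le2$.} Here $k=2$ and $\beta_1=\beta_2=\beta$. Take stereographic coordinates with $p_1=0$ and $p_2=\infty$, and write $m=f\,dx$. Since $\lambda=2+2\beta$,
\[
F(m)=\int f\log f+n|\beta|\int f\log|x|+\frac{n\lambda}2\iint f(x)f(y)\log|x-y|+C.
\]
The set $\mathcal P$ consists of the densities comparable to $|x|^{n\beta}(1+|x|^2)^{-n(1+\beta)}$, so it is preserved by symmetric decreasing rearrangement. Rearrangement fixes the first term and does not increase the third, by the Riesz inequality (see \cite{CL}). It strictly decreases the second unless $f$ is already symmetric decreasing. By Lemma \ref{all}, every solution is radial.

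In these coordinates, solutions correspond to measures $|x|^{n\beta}e^{nv}dx$ of mass $2\gamma_n(1+\beta)$ with
\[
v(x)=\frac1{\gamma_n}\int\log\frac{1+|y|}{|x-y|}\,|y|^{n\beta}e^{nv(y)}dy+C.
\]
This equation has a radial solution of that mass \cite[Theorems 1.1 and 1.2]{HMM}. The radial solution is unique up to dilation, by \cite{FM} for $n=4$ and by \cite[Theorem 1.2]{LLWY} for all $n\ge3$.
\end{proof}

\section{Symmetric solutions on $\CP^2$ and its double}

Let $\sigma_1,\sigma_2,\sigma_3$ be a left invariant orthonormal coframe on the unit sphere $S^3$. For a function $b(t)$, put
\[
\bar g=dt^2+e^{-2b}(\sigma_1^2+\sigma_2^2)+e^{4b}\sigma_3^2,\qquad S=8e^{2b}-2e^{8b},\qquad h=b''+\tfrac1{12}S_b,
\]
where $S_b=dS/db$. The Ricci eigenvalues of $\bar g$ are $-6b'^2$, $S/3+h$, $S/3+h$ and $S/3-2h$. Hence $\bar R=S-6b'^2$, and for functions $w(t)$,
\begin{equation}\label{PQ}
\begin{gathered}
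\bar Pw=w''''-(Vw')',\qquad V=\tfrac23S+8b'^2,\\
\bar Q=-\tfrac16\bar R''-2Sb'^2-12b'^4-3h^2.
\end{gathered}
\end{equation}

Define $\xi(t)$ by $\xi'=\frac23(1-\xi^3)$ and $\xi(0)=0$, and put $x=1-\xi^3$. For $b=b_0:=\frac12\log\xi$, the metric $x\xi\bar g$ is the Fubini--Study metric with Einstein constant $6$. The end $t=0$ is a projective line, the end $t=\infty$ is a point $p$, and $x=\sin^2d(\cdot,p)$. Smooth $U(2)$-invariant functions are smooth functions of $x\in[0,1]$. For this metric, $P=\Delta(\Delta-4)$, $Q=24$, $\int Q=12\pi^2$, and
\begin{equation}\label{FS}
\begin{gathered}
\Delta\log x=4/x-8,\qquad (4-\Delta)x^{-1}=4\pi^2\delta_p,\\
V-4=\tfrac49\xi^{-2}(1-\xi)^3(2+6\xi+3\xi^2+\xi^3)>0.
\end{gathered}
\end{equation}
Thus $V=2t^{-2}+O(t)$ near $0$, and $V-4=O(e^{-6t})$ at infinity.

Fix $\eta\in C_c^\infty(0,\infty)$ with $\eta\ge0$, $\eta\not\equiv0$, supported where $\xi^3>2/5$. Let $b=b_0+\epsilon\eta$ and $g_\epsilon=x\xi\bar g$. For small $\epsilon$, we still have $V>4$ and $\Ker P_\epsilon=\R$, and the volume form does not depend on $\epsilon$. Write the total $Q$-curvature as $8\pi^2(1+\alpha)$. By the Gauss--Bonnet--Chern and signature formulas, it is at most $12\pi^2$ for every metric on $\CP^2$. Hence
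\begin{equation}\label{alpha}
0\le\tfrac12-\alpha\le C\epsilon^2.
\end{equation}

By \eqref{FS}, the equation $P_\epsilon u+Q_\epsilon=8\pi^2(1+\alpha)\delta_p$ has a solution
\[
u_\epsilon=-\tfrac12(1+\alpha)\log x+v_\epsilon,\qquad v_\epsilon=c_\epsilon x+O(x^2),
\]
where $v_\epsilon$ is smooth, depends smoothly on $\epsilon$, and $v_0=0$. Write the resulting $Q$-flat metric as $e^{2u_\epsilon}g_\epsilon=e^{2\bar u}\bar g$. Its volume density is
\[
\omega(t)=e^{4\bar u}=x^{-2\alpha}\xi^2e^{4v_\epsilon}.
\]
This is asymptotic to the density $\omega_\infty=Ae^{4\alpha t}$ of a cone, for some $A>0$. The next lemma says that the metric has more volume than its cone.

\begin{lem}\label{vol}
For small $\epsilon>0$, we have $\omega>\omega_\infty$ for large $t$, and
\[
\mathcal V:=\int_0^\infty(\omega-\omega_\infty)\,dt-\int_{-\infty}^0\omega_\infty\,dt\in(0,\infty].
\]
\end{lem}

\begin{proof}
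From $(\log x)'=-2(1-x)^{2/3}$ we get $\log x=-2t+t_0-\frac23x+O(x^2)$ for a constant $t_0$. So, uniformly in $\epsilon$,
\[
\omega/\omega_\infty=1+e^{t_0}\big(4c_\epsilon+\tfrac43\alpha-\tfrac23\big)e^{-2t}+O(e^{-4t}).
\]
By \eqref{alpha}, $\int_0^\infty e^{(4\alpha-2)t}dt\ge1/(4C\epsilon^2)$. It therefore suffices to prove that $\dot c>0$, where a dot denotes $d/d\epsilon$ at $\epsilon=0$.

Since $\dot\alpha=0$, we have $P\dot v=-(P_\epsilon u_0+Q_\epsilon)^{\displaystyle\cdot}$. Pair this with $\phi=1/x$. By \eqref{FS},
\[
\int\phi\,P\dot v\,dV=-4\pi^2\Delta\dot v(p)=-32\pi^2\dot c.
\]
At $\epsilon=0$, the function $y=\bar u'$ equals $(2+\xi^3)/(6\xi)$, and
\[
\phi''=4\phi'y=\frac{4\xi(2+\xi^3)}{3x}.
\]
Using \eqref{PQ} and integrating by parts, we find that $16\dot c$ is the first variation in the direction $\eta$ of $\int\mathcal L\,dt$, where
\[
\mathcal L=3\phi''b'^2-\phi\,(2Sb'^2+12b'^4+3h^2).
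\]
At $b=b_0$, we have $b'=x/(3\xi)$ and $h=2x(4\xi^3-1)/(9\xi^2)$. Hence
\[
\mathcal L_{b'}=(\mathcal L_{b''})'=-\frac{16x(1+2\xi^3)}{9\xi^3},\qquad \mathcal L_b=\frac{32}{9\xi}\big((4\xi^3-1)^2-x^2\big)=\frac{32}3\xi^2(5\xi^3-2).
\]
Thus $\dot c=\frac23\int\xi^2(5\xi^3-2)\eta\,dt>0$.
\end{proof}

Fix such an $\epsilon$, and put $\beta_*=\alpha-1$. The divisor $\beta p$ has $\lambda=1+\alpha+\beta$. It is critical when $\lambda=2\alpha$ and supercritical when $\lambda<2\alpha$. We find solutions by comparing a test function with the energy of a bubble, as in \cite{DJLW}.

\begin{proof}[Proof of Theorem \ref{D}(a)]
For $z\in H^1_{\rm loc}(0,\infty)$, put
\[
E(z)=\int_0^\infty\big[z'^2+4(z-1)^2+(V-4)z^2\big]dt,\qquad Z_\lambda(z)=\int_0^\infty\omega\,e^{-4\lambda\int_0^tz}dt,
\]
and $J_\lambda=E-\frac2\lambda\log Z_\lambda$. Finiteness of $E$ forces $z(0)=0$, and it gives
\begin{equation}\label{sqrt}
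\Big|\int_0^t(z-1)\Big|\le\tfrac12\sqrt{tE(z)}.
\end{equation}

\emph{Step 1: the model problem.} For functions on $\R$, put
\[
E^0(z)=\int_\R\big[z'^2+4(z-\mathbf 1_{t>0})^2\big]dt,\qquad Z^0(z)=\int_\R\omega_\infty e^{-8\alpha\int_0^tz}dt.
\]
A direct computation shows that $J^0=E^0-\alpha^{-1}\log Z^0$ is translation invariant. The exponent satisfies
\[
4\alpha t-8\alpha\int_0^tz\le-4\alpha|t|+4\alpha\sqrt{|t|E^0(z)}.
\]
After a translation, its maximum is attained at $t=0$, and then $Z^0\le C(1+E^0)$. By weak compactness and dominated convergence, $J^0$ attains its infimum $J_\infty$ at some $z_0$.

The Euler--Lagrange equation is $-z_0''+4z_0=4N_0$, where $N_0$ is the distribution function of the normalized integrand of $Z^0$. So $z_0=e^{-2|\cdot|}*N_0$. As $0<N_0\le Ce^{3\alpha t}$ and $3\alpha<2$, we have $z_0>0$ and $z_0+|z_0'|\le Ce^{3\alpha t}$.

\emph{Step 2: $\liminf_{E(z)\to\infty}J_{2\alpha}(z)\ge J_\infty$.} Suppose $E(z_j)\to\infty$ with $J_{2\alpha}(z_j)$ bounded above. Then $Z_{2\alpha}(z_j)\ge ce^{\alpha E(z_j)}$. By \eqref{sqrt}, any fixed interval contributes a negligible part of this integral. Extending $z_j$ by zero, we get $Z_{2\alpha}(z_j)\le(1+o(1))Z^0(z_j)$. Also $E\ge E^0$, and the claim follows.

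\emph{Step 3: a test function.} Let $\tilde z=z_0(\cdot-T)$ and $z_T=\chi\tilde z$, where $\chi$ is smooth, vanishes for $t\le1$ and equals $1$ for $t\ge2$. Put $\delta_T=\int_0^2(1-\chi)\tilde z$. By Step 1,
\[
E(z_T)=E^0(\tilde z)+8\delta_T+O(e^{-6\alpha T}),\qquad Z^0(\tilde z)\asymp e^{4\alpha T}.
\]
For $t\ge2$ we have $\int_0^tz_T=\int_0^t\tilde z-\delta_T$. Lemma \ref{vol} and Fatou's lemma give
\[
\liminf_{T\to\infty}\big[e^{-8\alpha\delta_T}Z_{2\alpha}(z_T)-Z^0(\tilde z)\big]\ge\mathcal V>0.
\]
Hence, for large $T$,
\[
J_{2\alpha}(z_T)\le J_\infty-ce^{-4\alpha T}+Ce^{-6\alpha T}<J_\infty.
\]

\emph{Step 4: the solution.} By Step 2, there is $K>E(z_T)$ with $\inf_{E=K}J_{2\alpha}>J_{2\alpha}(z_T)$. By \eqref{sqrt}, on the weakly compact set $\{E\le K\}$, $Z_\lambda$ is weakly continuous in $z$ and uniformly continuous in $\lambda$ near $2\alpha$. So for such $\lambda$, $J_\lambda$ has a minimizer $z$ on this set, and $E(z)<K$. It satisfies
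\begin{equation}\label{ode}
-z''+Vz=4N,
\end{equation}
where $N$ is the distribution function of the probability measure $m$ proportional to $\omega e^{-4\lambda\int_0^tz}dt$.

Put $w=-\lambda\int_0^tz$, and regard $m$ as an invariant measure on $\CP^2$. A smooth invariant function $\varphi$ equals $\varphi(0)+at^3+O(t^6)$ near $t=0$, so $\varphi'''-V\varphi'\to0$ there. Its derivatives are $O(e^{-2t})$ at infinity. Testing \eqref{ode} with $\varphi'$, we get
\[
\int wP_\epsilon\varphi\,dV=-2\pi^2\lambda\int_0^\infty(z'\varphi''+Vz\varphi')\,dt=8\pi^2\lambda\Big(\int\varphi\,dm-\varphi(p)\Big).
\]
By invariance, $P_\epsilon w=8\pi^2\lambda(m-\delta_p)$. Thus $u_\epsilon+w$ solves \eqref{eq} with $\beta=\lambda-1-\alpha$.
\end{proof}

For part (b), we use a supercritical solution as a subsolution on the double.

\begin{proof}[Proof of Theorem \ref{D}(b)]
\emph{Step 1: the conformal class.} Let $\chi$ be smooth and nonincreasing, equal to $1$ for $t\le-2$ and to $0$ for $t\ge-1$. For large $L$, define $b_L$ and $u_L$ on $(0,L]$ by
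\[
b_L=\chi(t-L)b,\qquad u_L'=\chi(t-L)\bar u',\qquad u_L=\bar u\ \text{ for }t\le L-2.
\]
Extend both by the reflection $t\mapsto2L-t$. Let $\bar g_L$ and $V_L$ be the metric and coefficient associated with $b_L$. Then $g_L=e^{2u_L}\bar g_L$ is a smooth metric on $\CP^2\#\overline{\CP}{}^2$, and $V_L\ge3$. Put $\omega_L=e^{4u_L}$.

The scalar curvature of $g_L$ is positive. Indeed, $x(R_\epsilon/6-\Delta u_\epsilon-|\nabla u_\epsilon|^2)$ equals $(3+x)/4$ at $\epsilon=0$, so it is positive for small $\epsilon$. On the neck $|t-L|\le2$,
\[
\bar R_L/6-u_L''-u_L'^2\ge1-\alpha^2-o(1).
\]
The $Q$-curvature of $g_L$ is supported in the neck. By \eqref{PQ}, its integral is $8\pi^2\lambda_L$ with $\lambda_L\to2\alpha\le1$. Let $N_L(t)$ be the fraction of this integral carried by $(0,t)$. It is bounded uniformly in $L$.

\emph{Step 2: a monotone map.} Given a bounded function $N$ on $(0,2L)$, solve
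\[
-z''+V_Lz=4(N-N_L),\qquad z(0)=z(2L)=0,\qquad \int V_Lz^2<\infty.
\]
Let $\mathcal SN$ be the distribution function of the probability measure proportional to $\omega_Le^{-4\lambda_L\int_0^tz}dt$. By the maximum principle, increasing $N$ increases $z$. This multiplies the density by a nonincreasing factor, so $\mathcal S$ preserves order. As in Step 4 above, a fixed point gives a constant $Q$-curvature metric $e^{2w}g_L$ with $w=-\lambda_L\int_0^tz$. It is smooth by Lemma \ref{corr}.

\emph{Step 3: a subsolution.} Fix $\lambda<2\alpha$ close to $2\alpha$, and let $z^-,m^-,N^-$ be the corresponding solution of \eqref{ode}. Then $z^-\to1$ at infinity, $0<z^-\le1$ by the maximum principle, and $1-N^-=O(e^{-t})$ by \eqref{sqrt}. We claim that $\mathcal SN^-\ge N^-$ for large $L$.

Let $z_L$ be the function $z$ that Step 2 associates with $N^-$. Applying $-\partial_t^2+V_L$ to $z_L-\chi(t-L)z^-$ gives $O(e^{-|t-L|})$. By the maximum principle,
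\[
|z_L-\chi(t-L)z^-|\le Ce^{-|t-L|}.
\]
Also $\omega_L/\omega\le Ce^{-8\alpha(t-L)}$ for $t\ge L$. Therefore
\[
\frac{\omega_L}\omega\exp\Big(4\lambda\int_0^tz^--4\lambda_L\int_0^tz_L\Big)\le C\exp\Big(-4(\lambda_L-\lambda)\int_0^{\min(t,L)}z^-\Big).
\]
The left side converges locally uniformly on $[0,\infty)$ to $\exp\big(-4(2\alpha-\lambda)\int_0^tz^-\big)$.

So $\mathcal SN^-(t)=\int_0^t\varrho_L\,dm^-$, where $\varrho_L$ converges locally uniformly to a strictly decreasing function $\varrho$ with $\int\varrho\,dm^-=1$. Moreover, $\varrho_L\le1$ beyond some fixed $t_1$. For $t\ge t_1$, this last bound gives the claim. Near $t=0$, the claim holds because $\varrho_L\ge1$. On the remaining compact interval, it follows from the strict inequality $\int_0^t\varrho\,dm^->N^-(t)$.

\emph{Step 4: conclusion.} The iterates $\mathcal S^jN^-$ increase to a fixed point $N\ge N^-$. For large $L$ we have $N(L)>1/2$, so the resulting metric is not invariant under the reflection.

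On the other hand, the conformal group of $g_L$ is compact by the Ferrand--Obata theorem \cite{Fe}, and $\Ker P=\R$ by \cite{Gu}. Remark \ref{inv} gives a solution invariant under the whole conformal group. Scale both solutions to unit volume. An isometry between them would be a conformal transformation, and would force them to coincide. So they are not isometric.
\end{proof}

\end{document}
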